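\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\title[Positivity via multiplicities]{Positivity in totally sign-skew-symmetric cluster algebras via multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Li and Pan that the cluster variables of a totally sign-skew-symmetric cluster algebra have non-negative Laurent coefficients in every cluster. It has two parts: (i) a system of polynomial congruences attaches to each exchange matrix a commutative algebra that is compatible with mutation; (ii) formal arcs in the algebra of the transposed matrix define finite modules whose ranks are the Laurent coefficients. No polytopes, scattering diagrams or results in rank 2 are used.
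\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and preliminaries}

\subsection{Introduction}

Fomin and Zelevinsky \cite{FZ1} defined cluster algebras for totally sign-skew-symmetric (TSSS) matrices, proved the Laurent phenomenon, and conjectured that the Laurent coefficients are non-negative. The conjecture was proved by Lee and Schiffler \cite{LS} for skew-symmetric matrices, by Gross, Hacking, Keel and Kontsevich \cite{GHKK} for skew-symmetrizable ones, and by Huang and Li \cite{HL} for acyclic ones. The general case is due to Li and Pan \cite[Corollary 4.2]{LP}, and we know of no other proof of it. Their argument starts from the greedy and theta bases in rank 2 and builds a weighted polytope $N_h$ and a function $\rho_h$ for every $h\in\Z^n$ by a nested induction.

We prove this positivity theorem for every TSSS matrix, every semifield and every pair of seeds, by showing that {\bf each Laurent coefficient is the rank of a module}. Apart from the definition of mutation, the only inputs are the textbook facts in Section 2. Neither the Laurent phenomenon nor sign-coherence is assumed.

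In \cite{LP}, positivity is deduced from a structure theorem for $N_h$ and $\rho_h$ \cite[Section 3.4]{LP}, which also leads to the polytope basis. Our proof bypasses these objects. It does not reprove that structure theorem or the basis theorem.

Several ideas come from earlier work. Keel and Yu \cite{KY} construct an algebra by counting rational curves in an affine log Calabi--Yau variety, and explain positivity in the skew-symmetric case by counting disks. Section 3 is an elementary local analogue of their construction, and Theorem \ref{algebra} is modelled on the theta functions of \cite{GHKK}. Fei \cite{F} computes traces in the Keel--Yu algebra by polynomial congruences. Our congruences are of Bethe ansatz type. Passing from a polynomial to its complementary factor is the device behind the reproduction procedure of Mukhin and Varchenko \cite{MV} and the gauge theory dualities that Benini, Park and Zhao \cite{BPZ} relate to mutation. The use of Weierstrass division to describe formal arcs follows Drinfeld \cite{D}. We have not found elsewhere the argument of Section 4, which needs neither a skew-symmetrizer nor an affine variety.

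\subsection{Notions and notations on cluster algebras}

Write $[1,n]=\{1,\dots,n\}$ and $[a]_+=\max(a,0)$. Vectors are columns, $e_1,\dots,e_n$ is the standard basis of $\Z^n$, and $|q|=\sum_iq_i$.

An integer matrix $B=(b_{ij})_{n\times n}$ is {\bf sign-skew-symmetric} if $b_{ij}$ and $-b_{ji}$ have the same sign for all $i,j$. Its {\bf mutation} $B'=\mu_k(B)$ has $b'_{ij}=-b_{ij}$ if $k\in\{i,j\}$, and otherwise
\[b'_{ij}=b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+.\]
The matrix is {\bf TSSS} if all its iterated mutations are sign-skew-symmetric. Mutation commutes with transposition.

Fix a semifield $(\PP,\oplus,\cdot)$ and a cluster pattern of seeds $(X_t,Y_t,B_t)$ on the $n$-regular tree $\mathbb T_n$, with $B_t$ TSSS \cite{FZ1,FZ4}. For a seed $(X,Y,B)$ put $\hat y_j=y_j\prod_ix_i^{b_{ij}}$. Mutation in direction $k$ fixes $x_j$ for $j\neq k$, and
\[x_kx_k'=\frac{1+\hat y_k}{1\oplus y_k}\prod_ix_i^{[-b_{ik}]_+},\qquad y_k'=y_k^{-1},\qquad y_j'=y_jy_k^{[b_{kj}]_+}(1\oplus y_k)^{-b_{kj}}.\]
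Direct substitution gives
\begin{equation}\label{yhat}
\hat y_k'=\hat y_k^{-1},\qquad \hat y_j'=\hat y_j\hat y_k^{[b_{kj}]_+}(1+\hat y_k)^{-b_{kj}}\quad(j\neq k).
\end{equation}

\subsection{Main contents}

Section 2 lists the facts that we quote. Section 3 proves the following.

\smallskip\noindent$\spadesuit$ {\bf (Theorem \ref{algebra})} Each TSSS matrix determines a commutative algebra with a topological basis $\{\vartheta_w\}_{w\in\Z^n}$. The structure constants lie in $\N$ and are invariant under mutation.

\smallskip In Section 4 we use these algebras to define ranks $c_t(p)\in\N$. Section 5 identifies them with Laurent coefficients.

\smallskip\noindent$\spadesuit$ {\bf (Theorem \ref{main})} In a TSSS cluster algebra over any semifield $\PP$, every cluster monomial belongs to $\N\PP[X_t^{\pm1}]$ for every $t\in\mathbb T_n$.

\section{Some standard facts}

For a non-zero regular function $g$ on an irreducible complex variety $\Gamma$, write $\dv(g)=\sum_Z\ord_Z(g)Z$, where $Z$ runs over the irreducible subvarieties of codimension one.

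\begin{Lemma}[{\cite[Sections 1.2, 1.7 and 2.4]{Fu}}]\label{div}
(i) The number $\ord_Z(g)\in\N$ depends only on the analytic germ of $(\Gamma,g)$ at a general point of $Z$. It is unchanged by pull-back along a smooth morphism.

(ii) If $\{g=g'=0\}$ has codimension at least two, then, as cycles,
\[\sum_{Z}\ord_Z(g)\dv(g'|_Z)=\sum_{Z}\ord_Z(g')\dv(g|_Z).\]
\end{Lemma}

Let $(\cO,\mathfrak m)$ be a complete Noetherian local ring containing $\Q$. A bar denotes reduction modulo $\mathfrak m$. A monic polynomial is {\bf distinguished} if its reduction is a power of the variable $s$.

\begin{Lemma}[{\cite[Chapter VII, \S3.8]{B}, \cite[\S\S14, 28]{M}}]\label{local}
(i) (Weierstrass) Every series in $\cO[[s]]$ has a unique quotient and remainder on division by a distinguished polynomial. Every series with non-zero reduction is uniquely a unit times a distinguished polynomial.

(ii) (Cohen) Every subfield of $\cO$ lies in a coefficient field.

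(iii) If $F$ is a coefficient field and $\cO$ is finite over $F[[\lambda_1,\dots,\lambda_r]]$, with $\lambda_i$ mapping into $\mathfrak m$, then its rank is
\[\lim_{N\to\infty}r!\,N^{-r}\operatorname{length}\big(\cO/(\lambda_1,\dots,\lambda_r)^N\big).\]
In particular the rank does not depend on $F$.
\end{Lemma}

We also use Weierstrass preparation for germs of holomorphic functions.

\section{The algebra associated to an exchange matrix}

\subsection{Outline of the idea}

Group the terms of a Laurent expansion into lines parallel to $\hat y_k$. On a line where $x_k$ has exponent $m$, the expansions before and after the mutation $\mu_k$ are, up to monomials, one common polynomial times $(1+\hat y_k)^{[-m]_+}$ and $(1+\hat y_k)^{[m]_+}$ respectively. Positivity is hard because one must divide by such a factor. We shall show that the coefficients of the common polynomial are themselves ranks, and that the binomial coefficients count subsets of the roots of one equation.

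For these ranks to be finite we need functions with every leading exponent in $\Z^n$ that are compatible with mutation. This section supplies them. We do not claim, or need, that the algebra they span is a cluster algebra.

\subsection{Structure constants}

Let $A=(a_{ij})$ be a TSSS matrix, $\mathbf w=(w^1,\dots,w^r)$ a tuple of vectors in $\Z^n$, and $q\in\N^n$. Let $M=M(\mathbf w;q)$ be the smooth variety of triples $(z,f,v)$, where $z\in\C^r$, each $f_k\in\C[s]$ is monic of degree $q_k$, and each $v_k$ is a unit of $\C[s]/(f_k)$. We call the $z_l$ {\bf marked points}. Consider the congruences
\begin{equation}\label{bethe}
E_k:=v_k\prod_l(s-z_l)^{w^l_k}\prod_jf_j^{a_{kj}}\equiv-1\pmod{f_k},\qquad k\in[1,n].
\end{equation}
They determine $v$ on the open set of $(z,f)$ where each $f_k$ is coprime to the factors occurring in $E_k$ with non-zero exponent. Let $\Gamma=\Gamma(\mathbf w;q)\subseteq M$ be the closure of this graph. It is irreducible of dimension $r+|q|$. A point of the graph is {\bf simple} if the marked points and all roots of all $f_k$ are pairwise distinct. Simple points are dense in $\Gamma$. For $r\geqslant1$ put
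\[\Delta(\mathbf w;q)=\{z_1=\dots=z_r,\ f_k=(s-z_1)^{q_k}\text{ for all }k\}\subseteq M.\]
This set is irreducible of dimension $1+|q|$.

\begin{Definition}
Let $\alpha(w,w';q)\in\N$ be the coefficient of $\Delta(w,w';q)$ in the divisor of $z_1-z_2$ on $\Gamma(w,w';q)$. It is zero if $\Delta\not\subseteq\Gamma$. For $q\notin\N^n$ set $\alpha(w,w';q)=0$.
\end{Definition}

Clearly $\alpha$ is symmetric in $w,w'$, and $\alpha(w,w';0)=1$. Moreover $\alpha(0,w';q)=0$ for $q\neq0$. Indeed, in this case $\Gamma$ is invariant under moving $z_1$. If it contained $\Delta$, then by dimension it would equal $\{f_k=(s-z_2)^{q_k}\text{ for all }k\}$, which has no simple point.

The varieties $\Gamma$ split locally. Fix a point of $M$ and $c\in\C$. Call the marked points and roots located at $c$ {\bf inner}, and the others {\bf outer}. Near the chosen point we have a holomorphic factorization $f_k=f_k^{in}f_k^{out}$. Let $v_k^{in}$ be $v_k$ times the outer factors of $E_k$, taken modulo $f_k^{in}$, and define $v_k^{out}$ in the same way. By the Chinese remainder theorem this gives local analytic isomorphisms
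\begin{equation}\label{split}
M\cong M^{in}\times M^{out},\qquad \Gamma\cong\Gamma^{in}\times\Gamma^{out}.
\end{equation}

\begin{Proposition}\label{assoc}
For all $w^1,w^2,w^3$ and $q$, the sum
\[\sum_{d\in\N^n}\alpha(w^1,w^2;d)\,\alpha(w^1+w^2+Ad,w^3;q-d)\]
is symmetric in $w^1,w^2,w^3$.
\end{Proposition}

\begin{proof}
Let $\Gamma=\Gamma(w^1,w^2,w^3;q)$, of dimension $|q|+3$. Write $d_k$ for the multiplicity of $z_1$ as a root of $f_k$. By \eqref{split} with $c=z_1$, the part of $\Gamma\cap\{z_1=z_2=z_3\}$ with given $d$ has dimension at most $(1+|d|)+|q-d|$. So $\Gamma\cap\{z_1=z_2=z_3\}$ has codimension at least two.

For $0\leqslant d\leqslant q$, consider the subvariety of $M$ where $z_1=z_2$ and $(s-z_1)^{d_k}\mid f_k$ for all $k$. Dividing $f_k$ by $(s-z_1)^{d_k}$ and reducing $v_k$ maps it to $M(w^1+w^2+Ad,w^3;q-d)$. This map is smooth and surjective with irreducible fibres. Let $Z_d$ be the preimage of $\Gamma(w^1+w^2+Ad,w^3;q-d)$. It is irreducible of dimension $|q|+2$.

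Let $Z$ be a component of $\Gamma\cap\{z_1=z_2\}$. At its general point $z_3\neq z_1$ and $d$ is locally constant on $Z$. There \eqref{split} places $Z$ inside $\Delta(w^1,w^2;d)\times\Gamma^{out}$, which has the same dimension as $Z$. So $Z$ contains an open set of points with simple outer part, and therefore $Z=Z_d$. Applying \eqref{split} at a general point of each $Z_d$, where $\Gamma^{out}$ is smooth, we get
\[\dv(z_1-z_2)=\sum_d\alpha(w^1,w^2;d)\,Z_d.\]
By smooth pull-back, the coefficient of $\Delta(w^1,w^2,w^3;q)$ in $\dv((z_2-z_3)|_{Z_d})$ is $\alpha(w^1+w^2+Ad,w^3;q-d)$. Lemma \ref{div}(ii), applied to $z_1-z_2$ and $z_2-z_3$, shows that our sum is unchanged when $w^1$ and $w^3$ are interchanged. It is visibly symmetric in $w^1,w^2$.
\end{proof}

Fix $k$ and let $A'=\mu_k(A)$. Define a bijection $T$ of $\Z^n$ by mutating $w$ as an extra column of $A$:
\[(Tw)_k=-w_k,\qquad (Tw)_j=w_j+[a_{jk}]_+[w_k]_+-[-a_{jk}]_+[-w_k]_+\quad(j\neq k).\]
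Given $w^1,w^2$ and $q$, put
\[P_\pm=[\pm w^1_k]_++[\pm w^2_k]_++\sum_j[\pm a_{kj}]_+q_j,\qquad \nu=\min(P_+,P_-).\]
Let $q'_k=\nu-q_k$ and $q'_j=q_j$ for $j\neq k$. For $m=w^1+w^2+Aq$ we have $[\pm m_k]_+=P_\pm-\nu$, and substitution gives
\begin{equation}\label{label}
Tm=Tw^1+Tw^2+A'q'.
\end{equation}

\begin{Proposition}\label{mut}
We have $\alpha_A(w^1,w^2;q)=\alpha_{A'}(Tw^1,Tw^2;q')$. In particular this number vanishes unless $q_k\leqslant\nu$.
\end{Proposition}

\begin{proof}
By symmetry we may assume $q\in\N^n$. We work near a general point of $\Delta$, translated so that $z_1=z_2=0$. Replace the class $v_k$ by a polynomial $v_k$ of large bounded degree with $v_k(0)\neq0$. On the side of $A'$ use $v'_k=v_k^{-1}$ for the same polynomial. Both changes are smooth pull-backs, so they do not affect $\alpha$. Put
\[H_\pm=\prod_l(s-z_l)^{[\pm w^l_k]_+}\prod_jf_j^{[\pm a_{kj}]_+},\]
so that $E_k=v_kH_+/H_-$. On $\Gamma$, the polynomial $f_k$ divides $H_-+v_kH_+$. At our point the latter is $s^{P_-}+v_ks^{P_+}$, which vanishes to order exactly $\nu$ at $0$. Thus both numbers are zero if $q_k>\nu$.

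Otherwise write $H_-+v_kH_+=WU$ near our point, where $W$ is monic of degree $\nu$ and $U$ is a unit near $s=0$. On the locus $f_k\mid W$, put $f'_k=W/f_k$ and, for $j\neq k$,
\[f'_j=f_j,\qquad v_j'=v_j\,v_k^{[a_{jk}]_+}U^{-a_{jk}}.\]
Since $W$ and $U$ do not involve $f_k$ or any $v_j$ with $j\neq k$, this is an analytic isomorphism onto the locus $f'_k\mid W$ for $A'$. It preserves $z_1-z_2$ and matches the two sets $\Delta$.

It remains to match the two varieties $\Gamma$. At a simple point, $H_+$ and $H_-$ are coprime, so $f_k'$ is coprime to both. Also $E'_k=E_k^{-1}\equiv-1\pmod{f'_k}$. Let $\sigma$ be a root of $f_j$ with $j\neq k$.
\begin{itemize}
\item If $a_{jk}<0$, then $a_{kj}>0$ and $H_+(\sigma)=0$. So $f_k=H_-/(f'_kU)$ at $\sigma$.
\item If $a_{jk}>0$, then $a_{kj}<0$ and $H_-(\sigma)=0$. So $f_k=v_kH_+/(f'_kU)$ at $\sigma$.
\end{itemize}
Substituting this for $f_k$ in $E_j(\sigma)$ gives exactly $E'_j(\sigma)$. If $a_{jk}=0$, then $E_j'=E_j$. Hence simple points map into the graph for $A'$. By density and symmetry the isomorphism identifies the two germs of $\Gamma$, and Lemma \ref{div}(i) applies.
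\end{proof}

\subsection{The algebra and its mutation}

Let $\cR=\cR(A)$ consist of the power series in $\kappa_1,\dots,\kappa_n$ whose coefficients are finite $\Q$-linear combinations of symbols $\vartheta_w$, $w\in\Z^n$. Define
\[\vartheta_w\vartheta_{w'}=\sum_{q\in\N^n}\alpha(w,w';q)\,\kappa^q\,\vartheta_{w+w'+Aq}.\]
This product is homogeneous for $\deg\vartheta_w=w$ and $\deg\kappa_j=-Ae_j$. Put $\xi_i=\vartheta_{e_i}$ and $\Xi_j=\kappa_j\prod_i\xi_i^{a_{ij}}$.

For $k\in[1,n]$ and $J=[1,n]\setminus\{k\}$, write $\kappa_J=(\kappa_j)_{j\in J}$. Let $\cR_k\subseteq\cR$ consist of the series with finitely many terms of each degree in $\kappa_J$. Let $\widehat\cR_k$ be the $\kappa_J$-adic completion of $\cR_k[\kappa_k^{-1}]$.

\begin{Theorem}\label{algebra}
(i) $\cR$ is a commutative associative algebra with unit $\vartheta_0$. It equals $\Q[\xi^{\pm1}][[\kappa]]$, and $\vartheta_w$ is $\xi^w$ times a power series in $\Xi_1,\dots,\Xi_n$ with constant term $1$.

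(ii) $\cR_k$ is a subring of $\Q[\xi^{\pm1},\kappa_k][[\kappa_J]]$. It is generated, $\kappa_J$-adically, by the $\kappa_i$, the $\xi_j^{\pm1}$ with $j\in J$, $\xi_k$ and $\vartheta_{-e_k}$. Moreover
\[\vartheta_w\equiv\xi^w(1+\Xi_k)^{[-w_k]_+}\pmod{\kappa_J}.\]

(iii) The formulas
\[\kappa'_k=\kappa_k^{-1},\qquad\kappa'_j=\kappa_j\kappa_k^{[a_{kj}]_+}\ (j\in J),\qquad\vartheta'_{Tw}=\kappa_k^{-[w_k]_+}\vartheta_w\]
identify the rings $\widehat\cR_k$ of $A$ and $A'$. Under this identification $\xi'_j=\xi_j$ for $j\in J$, and
\begin{equation}\label{exch}
\xi_k\xi'_k\equiv(1+\Xi_k)\prod_j\xi_j^{[-a_{jk}]_+}\pmod{\kappa_J}.
\end{equation}
\end{Theorem}

\begin{proof}
(i) Associativity is Proposition \ref{assoc}. Modulo $\kappa$ we have $\vartheta_w\vartheta_{w'}\equiv\vartheta_{w+w'}$. The rest follows from completeness and homogeneity.

(ii) The bound $q_k\leqslant\nu$ shows that $\cR_k$ is a ring. Modulo $\kappa_J$ only multiples $q$ of $e_k$ contribute. If $w_kw'_k\geqslant0$, then $\nu=0$ and $\vartheta_w\vartheta_{w'}\equiv\vartheta_{w+w'}$. For the pair $e_k,-e_k$ we have $\nu=1$, and $\alpha(e_k,-e_k;e_k)=1$ by Proposition \ref{mut}. Hence
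\begin{equation}\label{rel}
\xi_k\vartheta_{-e_k}=1+\Xi_k+\sum_{j\in J}\kappa_jg_j,\qquad g_j\in\cR_k.
\end{equation}
This proves all assertions modulo $\kappa_J$. Successive approximation finishes the proof.

(iii) In the notation of \eqref{label}, the formulas give
\[\kappa'^{\,q'}\vartheta'_{Tm}=\kappa_k^{-[w^1_k]_+-[w^2_k]_+}\kappa^q\vartheta_m.\]
So the two products agree by Proposition \ref{mut}. Finally $Te_j=e_j$ for $j\in J$, and $T(-e_k+\sum_j[-a_{jk}]_+e_j)=e_k$. Now \eqref{exch} follows from (ii).
\end{proof}

\section{Ranks associated to a cluster monomial}

\subsection{Construction of the ranks}

Fix a cluster monomial $X_{t_0}^{h_0}$, with $t_0\in\mathbb T_n$ and $h_0\in\N^n$. At a vertex $t$ we use the algebra $\cR(B_t^\top)$. Thus $a_{ij}=b_{ji}$ and $\Xi_k=\kappa_k\prod_j\xi_j^{b_{kj}}$.

We attach to each $t$ a vector $h=h_t\in\Z^n$ and a function $\varphi=\varphi_t:\Z^n\to\Z$. At $t_0$ take $h=h_0$ and $\varphi=0$. Along an edge from $t$ to $t'$ labelled $k$ and directed away from $t_0$, put
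\begin{equation}\label{data}
h'_k=-h_k,\qquad h'_j=h_j+[b_{jk}]_+h_k\ (j\neq k),\qquad\varphi'(Tw)=\varphi(w)-[w_k]_+h_k.
\end{equation}
For $p\in\Z^n$ write $m_k=h_k+\sum_jb_{kj}p_j$. This number does not depend on $p_k$.

Let $F$ be a field of characteristic zero. A tuple $u\in F[[s]]^n$ is {\bf generic} if the coefficients of $u_1,\dots,u_n$ together are algebraically independent over $\Q$.

\begin{Construction}\label{constr}
Fix $t$, $p\in\Z^n$ and a generic $u$. Let $J$ be $[1,n]$ or $[1,n]\setminus\{k\}$. Let $\cP$ be the power series ring over $F$ in variables $\lambda_j$ $(j\in J)$ and $\eta_{i,l}$ $(i\in[1,n],\ 1\leqslant l\leqslant p_i-\varphi(e_i))$. Put $\lambda_k=1$ if $k\notin J$. Consider the substitution
\[\psi(\xi_i)=f_i:=s^{p_i}+\sum_l\eta_{i,l}s^{p_i-l},\qquad\psi(\kappa_i)=\lambda_iu_i(s)s^{h_i}.\]
In an Artinian quotient $O$ of $\cP$, the $\lambda_j$ with $j\in J$ are nilpotent and the $f_i$ are invertible in $O((s))$. So $\psi(\vartheta_w)\in O((s))$ is defined, by Theorem \ref{algebra}(i) and (ii). In the limit its coefficients are elements of $\cP$.

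Let $I$ be the ideal generated by the coefficients of $s^l$ in $\psi(\vartheta_w)$, for all $w$ and all $l<\varphi(w)$. Put $\cO=\cP/I$. Over $\cO$, which may be the zero ring, we have
\begin{equation}\label{int}
\psi(\vartheta_w)\in s^{\varphi(w)}\cO[[s]]\quad\text{for all }w\in\Z^n.
\end{equation}
\end{Construction}

\begin{Lemma}\label{finite}
The ring $\cO$ is finite over $F[[\lambda_J]]$, and its rank does not depend on $F$ or $u$. The rank is also unchanged if $u$ is replaced by a tuple in $\cP[[s]]^n$ whose reduction is generic.
\end{Lemma}

\begin{proof}
Let $D$ be a quotient domain of $\cO/(\lambda_J)$. For $j\in J$ we have $f_j\psi(\vartheta_{-e_j})=1$ over $D$. By \eqref{int}, the distinguished polynomial $s^{-\varphi(e_j)}f_j$ divides a power of $s$ in $D[[s]]$. Uniqueness of Weierstrass preparation then forces $f_j=s^{p_j}$. If $k\notin J$, it follows that $f_k\psi(\vartheta_{-e_k})=1+u_ks^{m_k}$. This is a power of $s$ times a unit, so $f_k=s^{p_k}$ as well. Hence $D=F$. Thus $\cO/(\lambda_J)$ is Artinian, and $\cO$ is finite over $F[[\lambda_J]]$.

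The ring $\cO$ comes by extension of scalars from the field generated by the coefficients of $u$, and all such fields are isomorphic. So the rank is independent of $F$ and $u$.

Finally, let $\tilde u\in\cP[[s]]^n$ have generic reduction. Its coefficients generate a subfield of $\cP$, which lies in a coefficient field $\tilde F$. Since $\cP=\tilde F[[\lambda_J,\eta]]$, the ring defined with $\tilde u$ is the ring of Construction \ref{constr} for $(\tilde F,\tilde u)$. Now apply Lemma \ref{local}(iii).
\end{proof}

\begin{Definition}
Denote this rank by $c_t(p)$ if $J=[1,n]$, and by $c_{t,k}(p)$ if $J=[1,n]\setminus\{k\}$.
\end{Definition}

\begin{Lemma}\label{start}
For each $t$, only finitely many $c_t(p)$ are non-zero. Moreover $c_{t_0}(0)=1$, and $c_{t_0}(p)=0$ for $p\neq0$.
\end{Lemma}

\begin{proof}
If $\cO\neq0$, reduce \eqref{int} modulo the maximal ideal for $w=\pm e_i$. This gives $\varphi(e_i)\leqslant p_i\leqslant-\varphi(-e_i)$. At $t_0$ it forces $p=0$. In that case all $f_i=1$, and all $\psi(\kappa_i)$ lie in $\cP[[s]]$ because $h_0\in\N^n$. So $I=0$ and $\cO=F[[\lambda]]$.
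\end{proof}

\subsection{The ranks under mutation}

In this subsection $J=[1,n]\setminus\{k\}$.

\begin{Proposition}\label{binom}
For all $t$, $k$ and $p$,
\[c_t(p)=\sum_{r\geqslant0}\binom{[-m_k]_+}{r}\,c_{t,k}(p-re_k).\]
\end{Proposition}

\begin{proof}
Let $\cO$ be the ring defining $c_t(p)$, and let $K$ be the completed algebraic closure of the valued field $F((\lambda_k))$. Then $c_t(p)$ is the rank over $K[[\lambda_J]]$ of
\[\cO_K=\cO\otimes_{F[[\lambda]]}K[[\lambda_J]].\]
This ring is a finite product of complete local rings with residue field $K$. We identify the factors through their points with values in Artinian local $K$-algebras $(O,\mathfrak m)$ with residue field $K$.

{\bf Step 1: the equations.} Such a point gives nilpotent values to $\lambda_J$. Since $\cO$ is finite over $F[[\lambda]]$, it gives topologically nilpotent values to the $\eta_{i,l}$. Equivalently, the roots of the $\bar f_i$ lie in the disc $|s|<1$. The only further condition is that $I$ vanish at these values.

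Modulo any power of $(\lambda_J)$, Theorem \ref{algebra}(ii) gives $s^{-\varphi(w)}\psi(\vartheta_w)=G/Q$. Here $G\in\cP[[s]]$, and $Q$ is a product of powers of $s$ and of the distinguished polynomials $s^{-\varphi(e_i)}f_i$. The coefficients of the negative powers of $s$ in $G/Q$ generate the same ideal as the coefficients of the remainder of $G$ on division by $Q$. Over $O$, the series $G$ converges on the disc, and divisibility by $Q$ can be tested at each root of $\bar Q$. So $I$ vanishes if and only if
\begin{equation}\label{nopole}
\text{no function }s^{-\varphi(w)}\psi(\vartheta_w)\text{ has a pole in the disc.}
\end{equation}

{\bf Step 2: the closed points.} For $j\in J$ the reduction of $\psi(\vartheta_{-e_j})$ is $1/\bar f_j$, so $\bar f_j=s^{p_j}$. The reduction of $\psi(\vartheta_{-e_k})$ is then $(1+\lambda_ku_ks^{m_k})/\bar f_k$. By Weierstrass preparation, the numerator has exactly $[-m_k]_+$ zeros in the punctured disc, all simple. Hence
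\[\bar f_k=s^{p_k-r}\bar\omega,\qquad\bar\omega=\prod_{\zeta\in S}(s-\zeta),\]
where $S$ is a set of $r$ of these zeros. It suffices to show that the factor of $\cO_K$ belonging to $S$, which may be zero, has rank $c_{t,k}(p-re_k)$. We may assume $p_k-r\geqslant\varphi(e_k)$, since otherwise both are zero.

Over $O$ we can write uniquely $f_k=f_k^0\omega$, where $\omega$ is a monic lift of $\bar\omega$ and $f_k^0$ reduces to $s^{p_k-r}$. Put $f_j^0=f_j$ for $j\in J$. The lower coefficients $\eta^0$ of $f^0$ are the variables of Construction \ref{constr} for $p-re_k$.

{\bf Step 3: the condition on $S$.} We claim that for any values of $\lambda_J$ and $\eta^0$ in $\mathfrak m$, there is exactly one $\omega$ such that no $\psi(\vartheta_w)$ has a pole on $S$. By Theorem \ref{algebra}(ii), it is enough to consider $g=\psi(\vartheta_{-e_k})$.

We use induction on the length of $O$, the case $O=K$ being clear. Let $\mathfrak a\subseteq\mathfrak m$ be a non-zero ideal with $\mathfrak m\mathfrak a=0$, and lift the unique solution $\omega$ from $O/\mathfrak a$. All polar parts on $S$ then have coefficients in $\mathfrak a$, so the $\lambda_j$ with $j\in J$ kill them. By \eqref{rel}, $f_kg$ has no pole on $S$. Hence $g$ has at most simple poles there.

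The other lifts are $\omega+\varepsilon$, with $\varepsilon\in\mathfrak a[s]$ of degree less than $r$. Modulo $\kappa_J$ we have $\vartheta_{-e_k}\equiv(1+\Xi_k)/\xi_k$, and $\Xi_k$ does not involve $\xi_k$. So passing to $\omega+\varepsilon$ changes $g$ by $-\bar g\varepsilon/\bar\omega$. The zeros in Step 2 are simple, so $\bar g(\zeta)\neq0$ for $\zeta\in S$. Thus exactly one $\varepsilon$ removes all the poles. This proves the claim. By uniqueness $\omega$ is functorial in $O$, so its coefficients are given by elements of $\cP^0=K[[\lambda_J,\eta^0]]$.

{\bf Step 4: the condition at $0$.} The polynomial $\omega$ is a unit of $\cP^0[[s]]$. By Theorem \ref{algebra}(i), $\psi(\vartheta_w)=\omega^{w_k}\psi^0(\vartheta_w)$, where $\psi^0$ is the substitution formed with $f^0$ and
\[\tilde u_k=\lambda_ku_k,\qquad\tilde u_j=u_j\omega^{b_{jk}}\quad(j\in J).\]
So what remains of \eqref{nopole} is condition \eqref{int} for $\psi^0$. The factor belonging to $S$ is therefore the ring of Construction \ref{constr} for $J$ and $p-re_k$, formed with $\tilde u$.

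Let $F_k$ be the field generated by the coefficients of $u_k$. The coefficients of $\bar\omega$ are algebraic over $F_k((\lambda_k))$, while those of the $u_j$ with $j\in J$ are algebraically independent over this field. So the reduction of $\tilde u$ is generic. By Lemma \ref{finite} the rank is $c_{t,k}(p-re_k)$.
\end{proof}

\begin{Proposition}\label{edge}
Let $t,t'$ be as in \eqref{data}. Then $c_{t,k}(p)=c_{t',k}(p')$, where $p'_j=p_j$ for $j\in J$ and
\[p_k+p'_k=\sum_j[-b_{kj}]_+p_j-[-m_k]_+.\]
\end{Proposition}

\begin{proof}
Let $\cO$ be the ring defining $c_{t,k}(p)$, and suppose $\cO\neq0$. Since $\psi(\kappa_k)=u_ks^{h_k}$ is invertible, $\psi$ extends to $\widehat\cR_k$ over each Artinian quotient of $\cO$. By Theorem \ref{algebra}(iii) and \eqref{data}, condition \eqref{int} says equally that $\psi(\vartheta'_w)\in s^{\varphi'(w)}\cO[[s]]$ for all $w$.

By \eqref{exch}, the reduction of $\psi(\xi'_k)$ has order $p'_k$. Weierstrass preparation gives $\psi(\xi'_k)=f'_kU$. Here $f'_k$ has the shape required in Construction \ref{constr}, and $U\in\cO[[s]]$ is a unit whose reduction depends only on $u_k$.

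Let $\delta$ be the $k$-th component of the degree at $t$. Then
\[\delta(\xi_k)=1,\quad\delta(\xi'_k)=-1,\quad\delta(\xi_j)=\delta(\kappa_k)=0,\quad\delta(\kappa'_j)=-b_{jk}\qquad(j\in J).\]
Define a homomorphism $\psi'$ by $\psi'(a)=U^{\delta(a)}\psi(a)$ for homogeneous $a$. It sends $\xi'_k$ to $f'_k$, $\xi'_j$ to $f_j$, and $\kappa'_i$ to $\lambda_iu'_is^{h'_i}$, where
\[u'_k=u_k^{-1},\qquad u'_j=u_ju_k^{[b_{jk}]_+}U^{-b_{jk}}\quad(j\in J).\]
It also satisfies \eqref{int} at $t'$, because $U$ is a unit. The reduction of $u'$ is generic, so its coefficients lie in a coefficient field $F'$ of $\cO$. Let $\cO'$ be the ring defining $c_{t',k}(p')$, formed with $(F',u')$. Then $\psi'$ gives a local homomorphism $\cO'\to\cO$ fixing $\lambda_J$.

Its image contains $F'$, $\lambda_J$, the coefficients of the $f_j$ with $j\in J$, and those of $\psi'(\xi_k)=Uf_k$. Applying Weierstrass preparation inside the image and using uniqueness, we see that it contains the coefficients of $f_k$ too. So the homomorphism is surjective, and Lemma \ref{local}(iii) gives $c_{t',k}(p')\geqslant c_{t,k}(p)$. This inequality is trivial if $\cO=0$.

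For the reverse inequality, run the same argument from $t'$. Use the inverse of the identification in Theorem \ref{algebra}(iii), the grading $-\delta$, and the same congruence \eqref{exch}.
\end{proof}

\section{Positivity of cluster variables}

\begin{Theorem}\label{main}
Let $X_{t_0}^{h_0}$ be a cluster monomial of a TSSS cluster algebra over a semifield $\PP$. For every $t\in\mathbb T_n$ there is $\pi_t\in\PP$ such that
\[X_{t_0}^{h_0}=\pi_t\,X_t^{h_t}\sum_{p\in\Z^n}c_t(p)\,\hat Y_t^{\,p}.\]
In particular $X_{t_0}^{h_0}\in\N\PP[X_t^{\pm1}]$.
\end{Theorem}

\begin{proof}
Put $L_t=X_t^{h_t}\sum_pc_t(p)\hat Y_t^{\,p}$. By Lemma \ref{start} the sum is finite and $L_{t_0}=X_{t_0}^{h_0}$. So it suffices to show that $L_{t'}/L_t\in\PP$ for $t,t'$ as in \eqref{data}.

Fix $(p_j)_{j\neq k}$ and put
\[N_\pm=\sum_j[\pm b_{kj}]_+p_j,\qquad m=h_k+N_+-N_-,\qquad G=\sum_{p_k}c_{t,k}(p)\,\hat y_k^{p_k}.\]
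Let $\Pi=\prod_{j\neq k}\hat y_j^{p_j}$, and define $\Pi'$ in the same way at $t'$, where $m$ is replaced by $-m$. By Propositions \ref{binom} and \ref{edge}, the terms of $L_t$ and $L_{t'}$ with these $p_j$ add up to
\[X^h\,\Pi\,(1+\hat y_k)^{[-m]_+}G\qquad\text{and}\qquad X'^{\,h'}\,\Pi'\,(1+\hat y_k^{-1})^{[m]_+}\,\hat y_k^{[-m]_+-N_-}G\]
respectively. The exchange relation and \eqref{yhat} give
\[X'^{\,h'}=\pi X^h\hat y_k^{h_k}(1+\hat y_k)^{-h_k},\qquad \Pi'=\Pi\,\hat y_k^{N_+}(1+\hat y_k)^{N_--N_+},\]
where $\pi=((1\oplus y_k)/y_k)^{h_k}\in\PP$. After this substitution, the second expression has $1+\hat y_k$ to the power $[m]_+-m=[-m]_+$, and $\hat y_k$ to the power $m-[m]_++[-m]_+=0$. So it is $\pi$ times the first. As $\pi$ does not depend on $p$, we get $L_{t'}=\pi L_t$.
\end{proof}

\begin{Corollary}
If a TSSS cluster algebra has principal coefficients at the seed $(X,Y,B)$, then every cluster variable lies in $\N[Y][X^{\pm1}]$.
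\end{Corollary}

\begin{proof}
By Theorem \ref{main}, each cluster variable lies in $\N[Y^{\pm1}][X^{\pm1}]$. The $y_j$-adic order of a sum of two such elements is the minimum of their orders. In a tropical semifield, the smaller of the orders of the two coefficients of an exchange relation is $0$. By induction every cluster variable has $y_j$-adic order $0$, so no negative power of $y_j$ occurs.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BPZ} F. Benini, D. S. Park and P. Zhao, Cluster algebras from dualities of 2d $\mathcal N=(2,2)$ quiver gauge theories, Comm. Math. Phys. 340 (2015), 47--104.

\bibitem{B} N. Bourbaki, Commutative Algebra, Chapters 1--7, Springer, 1989.

\bibitem{D} V. Drinfeld, On the Grinberg--Kazhdan formal arc theorem, arXiv:math/0203263.

\bibitem{F} J. Fei, Theta functions and intrinsic mirrors of Laurent phenomenon algebras, arXiv:2611.32571.

\bibitem{FZ1} S. Fomin and A. Zelevinsky, Cluster algebras I: Foundations, J. Amer. Math. Soc. 15 (2002), 497--529.

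\bibitem{FZ4} S. Fomin and A. Zelevinsky, Cluster algebras IV: Coefficients, Compos. Math. 143 (2007), 112--164.

\bibitem{Fu} W. Fulton, Intersection Theory, second edition, Springer, 1998.

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, Canonical bases for cluster algebras, J. Amer. Math. Soc. 31 (2018), 497--608.

\bibitem{HL} M. Huang and F. Li, Unfolding of sign-skew-symmetric cluster algebras and its applications to positivity and $F$-polynomials, Adv. Math. 340 (2018), 221--283.

\bibitem{KY} S. Keel and T. Y. Yu, The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus, Ann. of Math. 198 (2023), 419--536.

\bibitem{LS} K. Lee and R. Schiffler, Positivity for cluster algebras, Ann. of Math. 182 (2015), 73--125.

\bibitem{LP} F. Li and J. Pan, Recurrence formula, positivity and polytope basis in cluster algebras via Newton polytopes, arXiv:2201.01440.

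\bibitem{M} H. Matsumura, Commutative Ring Theory, Cambridge University Press, 1986.

\bibitem{MV} E. Mukhin and A. Varchenko, Critical points of master functions and flag varieties, Commun. Contemp. Math. 6 (2004), 111--163.

\end{thebibliography}
\end{document}
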